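\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,left=25mm,right=25mm,top=22mm,bottom=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\def\<{\langle}
\def\>{\rangle}
\def\d{\,{\rm d}}
\def\i{{\rm i}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\div{\operatorname{div}}
\def\supp{\operatorname{supp}}

\begin{document}

\title{The sharp threshold for regularization by rough transport noise\\ of the 2D Euler equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
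\maketitle

\begin{abstract}
We study the 2D Euler and mSQG equations on the torus with Kraichnan transport noise of spatial regularity $\alpha\in(0,1)$. For the Euler equation with vorticity in $L^p$, $2\le p<\infty$, we prove that pathwise uniqueness holds for all initial data if and only if $\alpha\le 1-1/p$. For $L^2$ data the threshold is thus $\alpha=1/2$. Above the threshold even uniqueness in law fails, and no external force is needed. For mSQG with $L^2$ data, we obtain well-posedness and endpoint anomalous regularity up to and including the scaling-critical exponent. The counterexample is an infinite chain of unstable vortices. It carries one bit of information up from arbitrarily small scales, and corrects at every step the error made by the noise.
\end{abstract}

\section{Introduction}

This paper concerns the active scalar equations
\begin{equation}\label{eq:main}
 \d\omega+u\cdot\nabla\omega\d t+\circ\d W\cdot\nabla\omega=0,\qquad u=\nabla^\perp(-\Delta)^{-\beta/2}\omega,\qquad \beta\in(1,2],
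\end{equation}
on $\T^2$. For $\beta=2$ this is the Euler equation in vorticity form, and for $\beta<2$ it is the modified Surface Quasi-Geostrophic (mSQG) equation. The noise $W$ is a divergence-free Kraichnan field of spatial regularity $\alpha\in(0,1)$, defined in Section \ref{sec:noise}. Luo and Tang \cite[Theorem 1.1]{LT} proved that \eqref{eq:main} with $L^2$ data is pathwise well posed, in a class of solutions with anomalous regularity, provided
\[
 \alpha<\tfrac14\big(\beta+1-\sqrt{(\beta-1)^2+4}\big).
\]
For the Euler equation this reads $\alpha<0.19\ldots$ We show that the exact range is $\alpha\le 1/2$, and we find the exact range for $L^p$ data for every finite $p\ge2$.

\subsection{Motivations}

The deterministic 2D Euler equation has a unique solution when the vorticity is bounded \cite{Yud}. Vishik \cite{Vis} showed that uniqueness fails for $L^p$ vorticity if a force is allowed; see \cite{CFMS} for a shorter proof. The force was removed very recently by Choi \cite{Choi}, Coiculescu \cite{Coi}, and Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2}.

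Rough transport noise acts in the opposite direction. Coghi and Maurelli \cite{CM} discovered that Kraichnan noise is coercive in the $H^{-1}$ balance and used this to restore uniqueness on $\R^2$. Their result was extended in \cite{BGM,JL1,JL2}. The widest range is due to Bagnara and Galeati \cite{BG}, who proved pathwise uniqueness on $\R^2$ for
\begin{equation}\label{eq:crit}
 \alpha\le \frac\beta2-\frac1p
\end{equation}
and $\alpha\le\beta-1$. Equality in \eqref{eq:crit} is the scaling-critical case. For the Euler equation in this range, Galeati, Luongo and Pappalettera \cite{GLP} obtained the endpoint Besov regularity of order $1-\alpha$, known before for passive scalars \cite{DGP}.

Pathwise uniqueness is expected to hold if and only if \eqref{eq:crit} does. This expectation is recorded in \cite[Section 1.1]{GLP}, where it is also noted that no supercritical counterexample is available. The deterministic examples do not directly provide one. For instance, the data of \cite{Choi,Coi} lie in every $L^p$, $p<\infty$, and are therefore subcritical for every $\alpha<1$. A counterexample needs a power singularity strong enough to dominate the noise. It must also tolerate a random perturbation that breaks every symmetry at every scale.

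\subsection{Main results}

Weak and admissible solutions are defined in Section \ref{sec:noise}. Admissibility is a bound on the $L^p$ tails that all vanishing viscosity limits satisfy. The number $\nu$ is the intensity of the noise.

\begin{theorem}[Sharp threshold]\label{thm:sharp}
Let $\beta=2$, $\nu>0$, $\alpha\in(0,1)$ and $p\in[2,\infty)$. Pathwise uniqueness of admissible solutions to \eqref{eq:main} holds for every $\omega_0\in L^p(\T^2)$ if and only if $\alpha\le1-1/p$. The same is true of uniqueness in law.
\end{theorem}

This is the combination of the next two theorems.

\begin{theorem}[Well-posedness and endpoint regularity]\label{thm:pos}
Let $\nu>0$, $\beta\in(1,2]$, $p\in[2,\infty)$, $0<\alpha\le\beta/2-1/p$ and $\alpha<\beta-1$. For every $\omega_0\in L^p(\T^2)$ and $T>0$, equation \eqref{eq:main} has a pathwise unique admissible solution. It is probabilistically strong, and
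\begin{equation}\label{eq:besov}
 \sup_{N\ge1}N^{2(1-\alpha)}\,\E\int_0^T\sum_{N\le|k|<2N}|\widehat\omega_k(t)|^2\d t<\infty .
\end{equation}
If $\beta=2$ or $\alpha<\beta/2-1/p$, then uniqueness holds among all weak solutions in $L^\infty(\Omega\times[0,T];L^p)$.
\end{theorem}

For $p=2$ the hypotheses reduce to $\alpha\le(\beta-1)/2$. Estimate \eqref{eq:besov} implies the $H^{1-\alpha-}$ regularity of \cite{LT}, and it cannot be improved to $H^{1-\alpha}$ in general \cite[Proposition 4.5]{LT}. Theorem \ref{thm:pos} is a periodic counterpart of the results of \cite{BG,GLP}, and its nonlinear estimate is that of \cite{BG}. The main contribution of this paper is the converse.

\begin{theorem}[Non-uniqueness in law]\label{thm:neg}
Let $\beta=2$, $\nu\ge0$, $p\in[2,\infty)$ and $1-1/p<\alpha<1$. Given $T,\varepsilon>0$, there is $\omega_0\in C^\infty(\T^2\setminus\{0\})$ with $\|\omega_0\|_{L^p}\le\varepsilon$ and the following property. Equation \eqref{eq:main} has two admissible solutions $\omega^+,\omega^-$ with datum $\omega_0$, on the same stochastic basis and with the same noise, and there are disjoint Borel sets $\mathcal A_\pm\subset C([0,T];H^{-1})$ such that
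\[
 \P(\omega^+\in\mathcal A_+)\ge1-\varepsilon,\qquad \P(\omega^-\in\mathcal A_-)\ge1-\varepsilon .
\]
\end{theorem}

Let us outline the proof. The datum is a sum of disjoint, slightly perturbed copies of one unstable vortex of zero circulation. The copies accumulate at the origin, and $|\omega_0(x)|\lesssim|x|^{-\gamma}$ with $2-2\alpha<\gamma<2/p$. When a vortex breaks up, its quadrupole field seeds the instability of the next one, which is slower by a factor $\Lambda$. Transmission of instability across scales along an array of vortices is the mechanism of \cite{HQSZ1,HQSZ2}. We claim no priority for that mechanism, nor for non-uniqueness when $\nu=0$, and we use no result from those papers. Three ingredients let the chain work in the presence of noise and for every $\gamma<1$.
\begin{itemize}
\item We never describe a vortex long after it has broken up. Its successor only sees a Laplace transform of its quadrupole, and analyticity makes this transform nonzero for generic $\Lambda$.
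\item A small bias in each vortex turns the passage from one vortex to the next into a planar map with an attracting cycle of period two. The two phases of this cycle give the two solutions, and errors do not accumulate.
\item For a vortex to dominate the debris of its predecessors, it must be much larger than they are. This alone would force $\gamma$ to be small. We therefore group the vortices into generations, and begin each generation with a tiny vortex placed far from the previous ones.
\end{itemize}

\begin{remark}
The construction needs $\gamma<1$, so that debris from small scales moves slowly. Consequently we do not settle the Euler equation with $\alpha\le1/2$ and $p<1/(1-\alpha)$, nor the necessity of \eqref{eq:crit} for $\beta<2$. For $\alpha>1/2$ the picture is complete: the critical exponent is $p=1/(1-\alpha)$, which equals $3$ for the Richardson--Kolmogorov value $\alpha=2/3$.
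\end{remark}

Section \ref{sec:prelim} fixes the setting, and Section \ref{sec:pos} proves Theorem \ref{thm:pos}. Section \ref{sec:vortex} studies one vortex in a weak external field. The deterministic chain is built in Section \ref{sec:chain}, and the noise is added in Section \ref{sec:neg}. The appendix contains the spectral analysis of the vortex.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and functional setting}\label{sec:notation}

Let $\T^2=\R^2/\Z^2$ and $K_\beta=\nabla^\perp(-\Delta)^{-\beta/2}$. All solutions have zero mean. We write $\|\cdot\|_q$ for the $L^q$ norm, and $\Pi_{l^\perp}$ for the orthogonal projection onto $l^\perp$.

From Section \ref{sec:vortex} on we take $\beta=2$ and change the sign of $\omega$, so that $u=K\omega:=\nabla^\perp\Delta^{-1}\omega$. We identify $\R^2$ with $\C$, and a bar denotes complex conjugation. In the plane,
\begin{equation}\label{eq:BS}
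 \overline{K\omega(x)}=\frac1{2\pi\i}\int\frac{\omega(x')}{x-x'}\d x',\qquad \|K\omega\|_\infty\lesssim\|\omega\|_1^{1/2}\|\omega\|_\infty^{1/2}.
\end{equation}
The norm of $\dot H^{-1}(\R^2)$ is $\|\xi\|_{-1}=\|K\xi\|_2$, so that $\|\div f\|_{-1}\le\|f\|_2$. We set
\begin{equation}\label{eq:R}
 \cR(\omega)=\frac1{2\pi\i}\iint\frac{\bar x-\bar x'}{x-x'}\,\omega(x)\omega(x')\d x\d x'.
\end{equation}
This quadratic form has a bounded kernel, is translation invariant, and vanishes on radial functions. Symmetrizing as in \cite{Sch} gives $\frac{\rm d}{{\rm d}t}\int\bar x^2\omega=\cR(\omega)$ for bounded, compactly supported Euler solutions. On $\T^2$ we define $\cR$ by taking the representative of $x-x'$ in $[-\frac12,\frac12)^2$.

We call a vector field on $[0,T]\times\R^2$ \emph{regular} if it is divergence free, belongs to $L^\infty_tW^{1,q}_{\rm loc}$ for some $q>2$, and is bounded by $C(1+|x|)$. By DiPerna--Lions theory \cite{DL}, a solution in $L^\infty_t(L^1\cap L^\infty)$ of the transport equation with a regular field is carried by a measure-preserving flow. Its $L^q$ norms are conserved. In the presence of a source they grow at most by the time integral of the norm of the source.

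\subsection{Choice of noise and notion of solution}\label{sec:noise}

We use the noise of \cite{LT}, allowing any $\alpha\in(0,1)$:
\[
 W_t(x)=\sqrt{2\nu}\sum_{k\ne0}\theta_k\sigma_k(x)B^k_t,\qquad \theta_k=c_\theta|k|^{-1-\alpha}\mathbf 1_{\{|k|\ge n_0\}},\qquad \sum_k\theta_k^2=1 .
\]
Here $n_0\ge1$ is fixed, and $\sigma_k=\pm|k|^{-1}k^\perp e^{2\pi\i k\cdot x}$ with signs such that $\sigma_{-k}=\overline{\sigma_k}$. The complex Brownian motions satisfy $B^{-k}=\overline{B^k}$ and $[B^k,B^l]_t=2\delta_{k,-l}t$. The field $W$ is spatially homogeneous, and
\begin{equation}\label{eq:cov}
 \E[W_1(x)\otimes W_1(x)]=2\nu I_2,\qquad \E|W_1(x)-W_1(x')|^2\lesssim|x-x'|^{2\alpha}.
\end{equation}
Equation \eqref{eq:main} is understood in its It\^o form, which is the case $\kappa=0$ of
\begin{equation}\label{eq:ito}
 \d\omega+\div(u\omega)\d t+\d W\cdot\nabla\omega=(\nu+\kappa)\Delta\omega\d t,\qquad u=K_\beta\omega .
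\end{equation}

\begin{definition}
A weak solution consists of a filtered probability space carrying $W$ and a progressively measurable process $\omega$, with weakly continuous paths in $L^2$, that satisfies \eqref{eq:ito} with $\kappa=0$ in the sense of distributions. For $\omega_0\in L^p$ it is \emph{admissible} if, almost surely,
\[
 \|(|\omega_t|-m)_+\|_p\le\|(|\omega_0|-m)_+\|_p\qquad\text{for all }t\in[0,T],\ m\ge0 .
\]
\end{definition}

We use two standard facts; see \cite{FGL} and \cite[Sections 3 and 4]{LT}.

\begin{itemize}
\item[(V1)] For $\kappa>0$ and smooth data, \eqref{eq:ito} has a unique strong solution in $C_tL^2\cap L^2_tH^1$. So does the linear equation obtained by replacing $u$ with a bounded, adapted, divergence-free field. In both cases $\int\Phi(\omega_t)$ is almost surely nonincreasing for convex $\Phi$. Indeed, in It\^o's formula the transport terms vanish and the correction cancels $\nu\Delta$.
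\item[(V2)] If $\kappa_n\to0$ and the data converge in $L^p$, $p\ge2$, then these solutions are tight in $C([0,T];H^{-1})$. Every limit in law, taken jointly with $W$, is an admissible solution. Here one uses the compactness of $K_\beta$ on $L^2$ and weak lower semicontinuity. The same applies jointly to two sequences driven by the same noise.
\end{itemize}

\section{Pathwise uniqueness and anomalous regularity}\label{sec:pos}

In this section the parameters are those of Theorem \ref{thm:pos}.

\subsection{Energy spectrum}

Let $\xi$ be bounded in $L^2$ and solve $\d\xi+\div f\d t+\d W\cdot\nabla\xi=\nu\Delta\xi\d t$, with $f$ bounded in $H^{-1}$. Put $Y_k=\E|\widehat\xi_k|^2$. For $\mu\ge0$ let $\phi_\mu(k)=(\mu^2+|k|^2)^{-1}$, and define $\psi$ by $\widehat\psi_k=\phi_\mu(k)\widehat\xi_k$. Apply It\^o's formula to each $|\widehat\xi_k|^2$, as in \cite[Lemma 3.3]{LT}, multiply by $\phi_\mu(k)$ and sum. All series converge absolutely because $|k|^2\phi_\mu(k)\le1$. We get
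\begin{equation}\label{eq:spec}
 \frac{\rm d}{{\rm d}t}\sum_k\phi_\mu(k)Y_k=2\E\<f,\nabla\psi\>+16\pi^2\nu\sum_kF_\mu(k)Y_k,
\end{equation}
where $F_\mu(k)=\sum_{l\ne-k}\theta_l^2|\Pi_{l^\perp}k|^2(\phi_\mu(k+l)-\phi_\mu(k))$. For $\mu=0$, the next lemma is the lattice version of the estimate of \cite{CM}.

\begin{lemma}\label{lem:coerc}
There are $c,C>0$ such that $F_\mu(k)\le-c|k|^2\phi_\mu(k)^{1+\alpha}+C\phi_\mu(k)$ for all $\mu\ge0$ and $k\neq0$.
\end{lemma}

\begin{proof}
Let $S=\mu^2+|k|^2$. Since $F_\mu\le1$, it suffices to treat large $S$. With $v=k/|k|$ and $b=|k|/\sqrt S\le1$,
\[
 F_\mu(k)=\frac{c_\theta^2|k|^2}{S^{1+\alpha}}\cdot\frac1S\sum_{|l|\ge n_0}f\Big(\frac l{\sqrt S}\Big),\qquad
 f(y)=\frac{(v\cdot y^\perp)^2}{|y|^{4+2\alpha}}\Big(\frac1{1+2b\,v\cdot y+|y|^2}-1\Big),
\]
where $f(y)=0$ if $v\cdot y^\perp=0$. We may replace $f$ by its even part. The last denominator is at least $(v\cdot y^\perp)^2$, so this even part is bounded by $C\min\{|y|^{-2\alpha},|y|^{-2-2\alpha}\}$. It is also equicontinuous in $y$ away from $0$ and $\pm v$. Hence, as $S\to\infty$, the Riemann sums approach the integral of the even part, uniformly in $(v,b)$. Finally,
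\[
 \int_0^{2\pi}\frac{\sin^2\vartheta\d\vartheta}{1+r^2+2br\cos\vartheta}=\frac{2\pi}{1+r^2+\sqrt{(1+r^2)^2-4b^2r^2}}\le\frac\pi{\max\{1,r^2\}},
\]
so that integral is at most $\pi\int_1^\infty r^{-1-2\alpha}(r^{-2}-1)\d r<0$.
\end{proof}

\subsection{Estimates of nonlinear terms}

Let $q=(\beta/2-\alpha)^{-1}\in(1,p]$. We follow \cite{BG}.

\begin{lemma}\label{lem:nonlin}
If $\rho\in L^p$ satisfies $\|(|\rho|-m)_+\|_q\le\epsilon$, then for $\psi\in H^2$,
\[
 |\<K_\beta\rho\cdot\nabla\psi,\Delta\psi\>|+|\<K_\beta\Delta\psi\cdot\nabla\psi,\rho\>|\le C\epsilon\|\nabla\psi\|_{H^{1-\alpha}}^2+C_{\epsilon,m}\|\nabla\psi\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $r\in(1,\infty)$ be such that $s:=1-\beta/2+1/r\in(2-\beta,1)$. Then $H^s$ embeds in $W^{2-\beta,r_1}\cap L^{r_2}$, where $1/r_1=(3-\beta-s)/2$ and $1/r_2=(1-s)/2$. Note that $1/r_1+1/r_2=1-1/r$. The first pairing equals $-\int\nabla K_\beta\rho:\nabla\psi\otimes\nabla\psi$, and $\nabla K_\beta$ has order $2-\beta$. By the fractional Leibniz rule for the first pairing and H\"older's inequality for the second, both are bounded by
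\[
 C\|\rho\|_r\|\nabla\psi\|_{W^{2-\beta,r_1}}\|\nabla\psi\|_{r_2}\lesssim\|\rho\|_r\|\nabla\psi\|_{H^s}^2 .
\]
Split $\rho$ into its truncation at height $m$ and a remainder. For the remainder take $r=q$, so that $s=1-\alpha>2-\beta$. For the truncation take $r$ slightly larger, so that $s<1-\alpha$, and use interpolation and Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
Admissible solutions exist by (V2). For every $\epsilon>0$ they satisfy the hypothesis of Lemma \ref{lem:nonlin} with a deterministic $m$ independent of time. If $q<p$, so does every solution bounded in $L^p$.

We apply \eqref{eq:spec} in two cases.
\begin{itemize}
\item[(a)] $\xi=\omega^1-\omega^2$, $\mu=0$ and $f=\xi K_\beta\omega^1+\omega^2K_\beta\xi$. If $\beta=2$, then $K_\beta\xi\cdot\nabla\psi=0$, and only $\omega^1$ has to satisfy the hypothesis of Lemma \ref{lem:nonlin}.
\item[(b)] $\xi=\omega$, $\mu\ge1$ and $f=\omega K_\beta\omega$. Here $\omega=\mu^2\psi-\Delta\psi/(4\pi^2)$, and the term $\mu^2\psi$ does not contribute to $\<f,\nabla\psi\>$.
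\end{itemize}
In both cases Lemma \ref{lem:nonlin} bounds $\<f,\nabla\psi\>$. Moreover,
\[
 \E\|\nabla\psi\|_{H^{1-\alpha}}^2\lesssim\sum_k|k|^2\phi_\mu^{1+\alpha}Y_k,\qquad \E\|\nabla\psi\|_2^2\lesssim\sum_k\phi_\mu Y_k .
\]
Taking $\epsilon$ small and using Lemma \ref{lem:coerc}, we obtain, with constants independent of $\mu$,
\[
 \frac{\rm d}{{\rm d}t}\sum_k\phi_\mu Y_k+c\sum_k|k|^2\phi_\mu^{1+\alpha}Y_k\le C\sum_k\phi_\mu Y_k .
\]
In case (a), Gr\"onwall's inequality gives all the uniqueness claims. The Yamada--Watanabe theorem \cite{Kur} then gives strong existence and uniqueness in law. In case (b) we have $\sum_k\phi_\mu Y_k\lesssim\mu^{-2}\|\omega_0\|_p^2$, and integrating in time with $\mu=N$ gives \eqref{eq:besov}.
\end{proof}

\section{An unstable vortex in a weak external field}\label{sec:vortex}

For a radial $V\in C_c^\infty(\R^2)$ of zero mean, the velocity $U=KV$ is compactly supported and tangent to circles. The linearized Euler operator is $\cL\xi=-U\cdot\nabla\xi-K\xi\cdot\nabla V$. The following result is proved in Appendix \ref{app}.

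\begin{proposition}\label{prop:vortex}
There are such a $V$, a number $z\in\C$ with $a:=\Re z>0$, a function $\eta=f(r)e^{2\i\vartheta}\in C_c^\infty$ with $\cL\eta=z\eta$, and a bounded $\R$-linear map $\ell:\dot H^{-1}\to\C$ with $\ell(\Re(y\eta))=y$ for $y\in\C$, such that
\begin{equation}\label{eq:semigroup}
 \|e^{t\cL}\xi-\Re(e^{zt}\ell(\xi)\eta)\|_{-1}\lesssim e^{3at/5}\|\xi\|_{-1},\qquad t\ge0 .
\end{equation}
Moreover $\int\bar x^2\eta\ne0$, and there is $c_1\ne0$ such that $\ell(-b\cdot\nabla V)=c_1S$ whenever $\overline{b(x)}=Sx$ with $S\in\C$.
\end{proposition}

\subsection{Convergence to the unstable trajectory}

\begin{definition}\label{def:pert}
Let $L\ge2a^{-1}\log(1/\epsilon)$. An \emph{$\epsilon$-perturbation} is a bounded, compactly supported solution on $[0,L]$ of
\begin{equation}\label{eq:forced}
 \partial_t\omega+(K\omega+b)\cdot\nabla\omega=0,\qquad\omega(0)=V+\Re(y\eta),
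\end{equation}
where $b$ is regular, $|b(t)|\le\epsilon$ on $\supp\omega(t)\cup\supp V$, $|y|\le\epsilon$, and the \emph{seed}
\[
 Y:=y-\int_0^Le^{-zt}\ell(b\cdot\nabla V)\d t
\]
satisfies $|Y|\ge\epsilon^{5/4}$.
\end{definition}

Clearly $|Y|\lesssim\epsilon$. Put $t_*=a^{-1}\log(1/|Y|)$ and $\tau=t-t_*$. Both $t_*$ and $L-t_*$ tend to infinity as $\epsilon\to0$. Let $\xi=\omega-V$ and $\|\xi\|=\|\xi\|_{-1}+\|\xi\|_2$. The use of two norms below is in the spirit of \cite{BGS}.

\begin{lemma}\label{lem:linear}
There is $\tau_0>0$ such that, for small $\epsilon$ and $0\le t\le t_*-\tau_0$,
\begin{align}
 \|\xi(t)\|&\lesssim\Theta(t):=e^{a\tau}+\epsilon e^{3at/5}\le e^{a\tau}+\epsilon^{1/4}e^{3a\tau/5},\label{eq:lin1}\\
 \|\xi(t)-\Re(Ye^{zt}\eta)\|_{-1}&\lesssim e^{3a\tau/2}+\epsilon^{1/4}e^{3a\tau/5}.\label{eq:lin2}
\end{align}
For all $t\in[0,L]$ we have $\supp\omega(t)\subset B(0,C(1+\tau_+))$ and $|\cR(\omega(t))|\lesssim\min\{1,e^{3a\tau/5}\}$.
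\end{lemma}

\begin{proof}
The perturbation satisfies
\begin{align}
 &\partial_t\xi=\cL\xi-b\cdot\nabla V-\div((K\xi+b)\xi),\label{eq:xi1}\\
 &\partial_t\xi+(K\omega+b)\cdot\nabla\xi=-(K\xi+b)\cdot\nabla V.\label{eq:xi2}
\end{align}
Since $\xi$ is bounded, $\|K\xi\|_\infty\lesssim\|\xi\|_{-1}+\|\xi\|_4\lesssim\|\xi\|^{1/2}$ whenever $\|\xi\|\le1$. Suppose that $\|\xi\|\le C_1\Theta\le1$ on $[0,t]$, with $C_1\ge1$. As $\epsilon\le\Theta$, the last term of \eqref{eq:xi1} has $\dot H^{-1}$ norm $O(C_1^{3/2}\Theta^{3/2})$. Duhamel's formula and \eqref{eq:semigroup} give
\begin{align*}
 \|\xi(t)-\Re(Ye^{zt}\eta)\|_{-1}&\lesssim\epsilon e^{3at/5}+C_1^{3/2}\int_0^te^{a(t-s)}\Theta(s)^{3/2}\d s\\
 &\lesssim\epsilon e^{3at/5}+C_1^{3/2}\big(e^{3a\tau/2}+\epsilon^{1/4}e^{a\tau}\big).
\end{align*}
In the last step we used $\epsilon^{3/2}e^{at}\le\epsilon^{1/4}e^{a\tau}$. By \eqref{eq:xi2}, $\|\xi(t)\|_2\lesssim\epsilon+\int_0^t(\|\xi\|_{-1}+\epsilon)\d s$. Therefore
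\[
 \|\xi(t)\|\le C\big(1+C_1^{3/2}(e^{-a\tau_0/2}+\epsilon^{1/4})\big)\Theta(t).
\]
Choose $C_1$ large, then $\tau_0$ large and $\epsilon$ small. A continuity argument proves \eqref{eq:lin1} and \eqref{eq:lin2}.

Up to time $t_*-\tau_0$ the radial speed of a particle is at most $\|K\xi\|_\infty+\epsilon\lesssim\Theta^{1/2}$, whose integral is bounded. Afterwards the speed is bounded. This controls the support. The bound on $\cR$ follows from \eqref{eq:lin1}, from $\cR(V)=0$, and from the conservation of $\|\omega\|_1$.
\end{proof}

\begin{lemma}\label{lem:ancient}
Define $\varphi$ by $e^{\i\varphi}=Ye^{zt_*}$. There is an Euler solution $\cV$ on $\R\times\R^2$ such that, for every sequence of $\epsilon$-perturbations with $\epsilon\to0$ and every $\tau\in\R$,
\[
 \omega(t_*+\tau,e^{-\i\varphi/2}\,\cdot)\rightharpoonup\cV(\tau)\quad\text{in }L^2 .
\]
\end{lemma}

\begin{proof}
The functions on the left are bounded. Locally in $\tau$ they have uniformly bounded supports and are weakly equicontinuous. Hence subsequences converge to Euler solutions $\cV$ with bounded vorticity and compact support. By Lemma \ref{lem:linear}, for $\tau\le-\tau_0$,
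\begin{equation}\label{eq:ancient}
 \|\cV(\tau)-V\|\lesssim e^{a\tau},\qquad\|\cV(\tau)-V-\Re(e^{z\tau}\eta)\|_{-1}\lesssim e^{3a\tau/2}.
\end{equation}
It remains to show that there is only one such limit.

First take $b=0$ and $y=\epsilon$. Then $\xi$ is smooth and $\Theta\le2e^{a\tau}$. Let $N=\|\xi\|_{W^{1,4}}$. While the support stays in a fixed ball, $\|K\xi\|_{W^{1,\infty}}\lesssim N$. The derivative $\partial_\vartheta$ commutes with $U\cdot\nabla$. The commutator of $\nabla$ with $U\cdot\nabla$ consists of a rotation of $\nabla\xi$, which preserves $|\nabla\xi|$, and a bounded multiple of $\partial_\vartheta\xi$. So \eqref{eq:xi2} gives the triangular system
\begin{gather*}
 \tfrac{\rm d}{{\rm d}t}\|\xi\|_4\lesssim\|\xi\|,\qquad
 \tfrac{\rm d}{{\rm d}t}\|\partial_\vartheta\xi\|_4\lesssim\|\xi\|+\|\xi\|_4+N^2,\\
 \tfrac{\rm d}{{\rm d}t}\|\nabla\xi\|_4\lesssim\|\xi\|+\|\xi\|_4+\|\partial_\vartheta\xi\|_4+N^2 .
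\end{gather*}
By \eqref{eq:lin1} and a continuity argument, $N\lesssim e^{a\tau}$ for $\tau\le-\tau_1$, with $\tau_1$ independent of $\epsilon$. Thus one limit $\cV_1=V+\xi_1$ satisfies $\|\xi_1\|_{W^{1,4}}\lesssim e^{a\tau}$ for $\tau\le-\tau_1$.

Let $\cV_2=V+\xi_2$ be any limit and $\zeta=\cV_2-\cV_1$. Then
\[
 \partial_\tau\zeta+K\cV_2\cdot\nabla\zeta=-K\zeta\cdot\nabla\cV_1,\qquad
 \partial_\tau\zeta=\cL\zeta-\div(\zeta K\xi_2+\xi_1K\zeta).
\]
We have $\|K\zeta\|_4\lesssim\|\zeta\|$ and $\|K\xi_2\|_\infty\lesssim e^{a\tau/2}$. Integrating from $-\infty$, which \eqref{eq:ancient} allows, we find for very negative $\tau$ that
\[
 \|\zeta(\tau)\|_2\lesssim\int_{-\infty}^\tau(\|\zeta\|_{-1}+e^{as}\|\zeta\|)\d s,\qquad
 \|\zeta(\tau)\|_{-1}\lesssim\int_{-\infty}^\tau e^{a(\tau-s)}e^{as/2}\|\zeta\|\d s .
\]
The first inequality and \eqref{eq:ancient} show that $n(\tau):=\sup_{s\le\tau}e^{-3as/2}\|\zeta(s)\|$ is finite. The two together give $n(\tau)\lesssim e^{a\tau/2}n(\tau)$. So $\zeta=0$ for very negative $\tau$, and then for all $\tau$ by Yudovich's theorem.
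\end{proof}

\subsection{The response of the vortex}

Since $|\cR(\cV(\tau))|\lesssim\min\{1,e^{a\tau}\}$, the function
\[
 \mathfrak h(\zeta)=\int_\R e^{-\zeta\tau}\cR(\cV(\tau))\d\tau
\]
is holomorphic for $0<\Re\zeta<a$. By \eqref{eq:ancient}, $\int\bar x^2\cV(\tau)=\frac12e^{z\tau}\int\bar x^2\eta+O(e^{3a\tau/2})$ is not constant. Its derivative $\cR(\cV)$ is thus not identically zero, and neither is $\mathfrak h$. Hence
\begin{equation}\label{eq:generic}
 \mathfrak h(z/\Lambda)\ne0\quad\text{for all but countably many }\Lambda>1 .
\end{equation}
Define a multiplicative map of $\C\setminus\{0\}$ by
\[
 G(Y)=Y|Y|^{-(1-1/\Lambda)z/a},\qquad\text{so that}\quad|G(Y)|=|Y|^{1/\Lambda}.
\]

\begin{proposition}\label{prop:response}
Fix $\Lambda\ge2$. As $\epsilon\to0$, uniformly over all $\epsilon$-perturbations,
\[
 \int_0^Le^{-zt/\Lambda}\cR(\omega(t))\d t=(\mathfrak h(z/\Lambda)+o(1))\,G(Y).
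\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:ancient} and the support bound, $e^{-\i\varphi}\cR(\omega(t_*+\tau))\to\cR(\cV(\tau))$ along any sequence. The function $e^{-a\tau/\Lambda}\min\{1,e^{3a\tau/5}\}$ is integrable, so dominated convergence applies. Finally, $e^{\i\varphi}e^{-zt_*/\Lambda}=G(Y)$.
\end{proof}

The next lemma provides the error correction.

\begin{lemma}\label{lem:cycle}
For all large $\Lambda$ there are points $s_\pm$ on the unit circle, with disjoint compact neighbourhoods $N_\pm$ not containing $s_++s_-$, such that
\[
 \Psi(s):=G(s_++s_--s)
\]
maps $N_\pm$ into the interior of $N_\mp$.
\end{lemma}

\begin{proof}
Let $\varkappa=\Im z/a$. Choose $\vartheta_0\in(0,\pi/4]$ with $\cot2\vartheta_0=|\varkappa|$, and put $s_\pm=e^{\pm\i\vartheta_0}$. Since $G$ fixes the unit circle pointwise, $\Psi(s_\pm)=s_\mp$ for every $\Lambda$.

For $\Lambda=\infty$ we have $G(Y)=\exp\i(\arg Y-\varkappa\log|Y|)$, so $\Psi$ takes values in the unit circle. Along the circle, the derivative of $\log(s_++s_--s)$ with respect to the angle at $s_\pm$ is $-\i e^{\pm2\i\vartheta_0}$. The angular derivative of $\Psi$ there is therefore $-\cos2\vartheta_0\mp\varkappa\sin2\vartheta_0$. One of these two numbers is zero, so $D(\Psi\circ\Psi)(s_+)$ is nilpotent.

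For large $\Lambda$ its spectral radius is less than one. Take for $N_+$ a small closed ball in an adapted norm, and for $N_-$ a sufficiently small compact neighbourhood of $\Psi(N_+)$.
\end{proof}

\section{A chain of vortices in the plane}\label{sec:chain}

\subsection{The configuration}

Fix $\gamma\in(0,1)$ and put $A=1000/a$. Using \eqref{eq:generic}, fix
\[
 \Lambda\ge\max\{10^4,\,2A\|\nabla U\|_\infty\}
\]
such that Lemma \ref{lem:cycle} applies and $h:=\mathfrak h(z/\Lambda)\ne0$. The last parameter is a large even integer $J$, and we set
\[
 M=\Lambda^{J/\gamma},\qquad L=A\log M .
\]
In this section, implicit constants may depend on $V,\gamma,\Lambda$ but not on $J$, and $o(1)$ refers to $J\to\infty$.

Write $j\in\Z$ as $j=gJ-k$ with $0\le k<J$. We call $g$ the \emph{generation} of $j$, and say that $j$ is \emph{last} if $k=0$. Vortex $j$ has rate $\lambda_j$, size $w_j$, and centre $x_j$ on the real axis, where
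\[
 \lambda_j=\Lambda^{-j},\quad w_j=M^{g-k},\quad
 D_j=\begin{cases}M^{110},&k=0,\\ M^{100},&k\ge1,\end{cases}\quad d_j=D_jw_j,\quad x_j=\sum_{i<j}d_i .
\]
Put $\Gamma_j=\lambda_jw_j^2$. Replacing $j$ by $j+J$ multiplies lengths by $M$ and rates by $M^{-\gamma}$. Note that $d_{j-1}\ge M^{99}w_j$.

If $j$ is last, let $\mathcal P(j)$ be the set of all $i\le j$. Otherwise let it be the set of $i\le j$ in the generation of $j$. Summing geometric series, and using $\gamma<1$ in the first bound, we get
\begin{equation}\label{eq:sums}
 \sum_{i\in\mathcal P(j)}\lambda_iw_i\lesssim\lambda_jw_j,\qquad
 \sum_{i\in\mathcal P(j)\setminus\{j\}}\Gamma_i\lesssim\frac{\Gamma_j}M,\qquad
 \sup_{i\in\mathcal P(j)}(|x_i-x_j|+w_i)\lesssim\frac{d_j}M .
\end{equation}

Let $c_2=-3\i\Lambda c_1/(2\pi z)$. A \emph{scale sequence} is a sequence $(Z_j)_{j\in\Z}$ of nonzero complex numbers, with $\log|Z_j|$ bounded, such that
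\begin{equation}\label{eq:Z}
 Z_j=-c_2h\,D_{j-1}^{-4}\,G(Z_{j-1}).
\end{equation}
The moduli are determined by $\log|Z_j|=\sum_{n\ge0}\Lambda^{-n}\log(|c_2h|D_{j-1-n}^{-4})$, and one argument can be chosen freely. Thus scale sequences exist and form a compact set, invariant under the shift by $J$. For large $J$,
\begin{equation}\label{eq:Zsize}
 M^{-442}\le|Z_j|\le M^{-399},\qquad D_{j-1}^{-4}M^{-442/\Lambda}\lesssim|Z_j|\lesssim D_{j-1}^{-4}.
\end{equation}

Consecutive vortices will be mirror images of each other. Given a function $\omega^j$ and a curve $X_j$ with $X_j(0)=x_j$, we define its \emph{local form} by
\[
 \tilde\omega^j(\lambda_jt,x)=\begin{cases}\lambda_j^{-1}\omega^j(t,X_j(t)+w_jx),&j\text{ even},\\ -\lambda_j^{-1}\omega^j(t,X_j(t)+w_j\bar x),&j\text{ odd}.\end{cases}
\]
The quantity $\cR_j(t):=\cR(\tilde\omega^j(t))$ does not depend on $X_j$. It equals $\Gamma_j^{-2}\cR(\omega^j(t/\lambda_j))$ for even $j$, and minus the conjugate of this expression for odd $j$. The \emph{signal} of vortex $j$ is
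\begin{equation}\label{eq:signal}
 s_j=\frac1{hG(Z_j)}\int_0^Le^{-zt/\Lambda}\cR_j(t)\d t .
\end{equation}

Let $I\subset\Z$ be an interval, possibly unbounded. For $j\in I$ we define $\omega_0^j$ by
\begin{equation}\label{eq:data}
 \tilde\omega^j_0=V+\Re(y_j\eta),\qquad y_j=(s_++s_-)Z_j .
\end{equation}
There is one exception. If $j=\min I$, we choose a value $s_{j-1}\in\{s_+,s_-\}$ and put $y_j=(s_++s_--s_{j-1})Z_j$.

\begin{definition}
Fix an even probability density $\varrho\in C_c^\infty(\R^2)$. A \emph{chain} is a family $(\omega^i)_{i\in I}$ of weakly continuous functions with data \eqref{eq:data}, such that $\|\omega^i(t)\|_q\le\|\omega^i_0\|_q$ for $1\le q\le\infty$ and
\[
 \partial_t\omega^i+\div(u\omega^i)=0,\qquad u=\sum_{i\in I}\Big(u^i-\int\varrho\,u^i\Big),\qquad u^i=K\omega^i .
\]
\end{definition}

We have $\|\nabla u^i\|_q\lesssim_q\lambda_iw_i^{2/q}$. These numbers are summable over $i\le0$ if $2<q<2/\gamma$, and over $i>0$ if $q>2/\gamma$. By Morrey's inequality, the series for $u$ converges locally uniformly, $u$ is regular, and
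\begin{equation}\label{eq:growth}
 |u(t,x)-u(t,x')|\le C_J(1+|x-x'|).
\end{equation}
In particular each $\omega^i$ is carried by the flow of $u$.

\begin{proposition}\label{prop:chain}
If $J$ is large enough, the following holds for every scale sequence, every $I$ and $j\in I$, and every chain defined on $[0,L/\lambda_j]$:
\[
 s_{j-1}\in N_\pm\quad\Longrightarrow\quad s_j\in\operatorname{int}N_\mp .
\]
\end{proposition}

In the rest of this section $j$ is fixed, and times range over $[0,L/\lambda_j]$.

\subsection{Confinement}

We split $I$ into \emph{blocks}: the singletons $\{i\}$ with $i\ge j$, the set $P=I\cap\mathcal P(j-1)$, and the set $O$ of the remaining indices. Empty blocks are discarded. For a block $E$, let $\omega^E=\sum_{i\in E}\omega^i$ and $u^E=K\omega^E$. We give $\lambda_E,w_E,x_E,d_E,\Gamma_E$ the values belonging to the index $\max E$. If $O\neq\emptyset$, then $\max O$ is last in the generation before that of $j$, and
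\begin{equation}\label{eq:O}
 D_{j-1}=M^{100},\qquad d_O=M^{110}w_O,\qquad w_P\le w_O,\qquad\lambda_O\le M\lambda_j .
\end{equation}
By \eqref{eq:BS} and \eqref{eq:sums}, $\|\omega^E\|_1\lesssim\Gamma_E$ and $\|u^E\|_\infty\lesssim\lambda_Ew_E$. The distances $d_{EF}=|x_E-x_F|$ between different blocks are at least $M^{99}\max\{w_E,w_F\}$. Together with \eqref{eq:O}, this gives
\begin{equation}\label{eq:crude}
 \sum_F\ \sup_{E\ne F}\frac{\Gamma_F}{d_{EF}^2}\lesssim\lambda_jM^{-198}.
\end{equation}
Let $X_E$ be any solution of $\dot X_E=(u-u^E)(t,X_E)$ with $X_E(0)=x_E$.

\begin{lemma}\label{lem:confine}
For all blocks $E\ne F$,
\[
 |X_E-X_F-(x_E-x_F)|\le M^{-197}d_{EF},\qquad\supp\omega^E\subset B(X_E,\rho_E),
\]
where $\rho_E=Cw_E\log M$ for $E=\{i\}$ with $i\ge j$, and $\rho_E=Cd_E/M$ for $E=P,O$.
\end{lemma}

\begin{proof}
Note that $\rho_E\lesssim d_{EF}/M$ for all $F\ne E$. Suppose that, up to some time, the two assertions hold with $M^{-197}d_{EF}$ and $\rho_E$ both replaced by $d_{EF}/10$, for all $E\ne F$. By \eqref{eq:BS}, if $x,x'$ are at distance at least $r$ from $\supp\omega^H$, then
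\[
 |u^H(x)|\lesssim\Gamma_H/r,\qquad|u^H(x)-u^H(x')|\lesssim\Gamma_H|x-x'|/r^2 .
\]
Hence \eqref{eq:crude} gives $|\dot X_E-\dot X_F|\lesssim\lambda_jM^{-198}d_{EF}$. For almost every particle $x(t)$ of the block $E$ it also gives
\[
 \tfrac{\rm d}{{\rm d}t}|x-X_E|\lesssim\lambda_Ew_E+\lambda_jM^{-198}|x-X_E| .
\]
Integrate over a time at most $L/\lambda_j$, using \eqref{eq:sums} for the initial radii and \eqref{eq:O} for $\lambda_O$. This yields the stated bounds, which improve the assumed ones.

The continuity argument closes even when there are infinitely many blocks. Indeed, by \eqref{eq:growth} and $\inf d_{EF}>0$, the deviations divided by $d_{EF}$ are equicontinuous in time.
\end{proof}

For $i\ge j$ we form $\tilde\omega^i$ using the curve $X_i=X_{\{i\}}$. It solves \eqref{eq:forced} with a regular field $b^i$. For even $i$,
\[
 b^i(\lambda_it,x)=\frac{(u-u^i)(t,X_i+w_ix)-(u-u^i)(t,X_i)}{\lambda_iw_i},
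\]
and for odd $i$ it is the mirror image of this field.

\subsection{The field felt by a vortex}

\begin{lemma}\label{lem:field}
Let $D=D_{j-1}$. For $0\le t\le L$ and $|x|\le C\log M$,
\[
 \overline{b^j(t,x)}=D^{-4}\Big(-\frac{3\i\Lambda}{2\pi}\,x\int_0^{\Lambda t}\cR_{j-1}(t')\d t'+O(M^{-1/2})\Big),
\]
where the integral is omitted if $j=\min I$.
\end{lemma}

\begin{proof}
The reflection $\omega(x)\mapsto-\omega(\bar x)$ preserves the equations and the centres, so we may assume that $j$ is even. For $E\ne\{j\}$, the function $\overline{u^E}$ is holomorphic on the disc $\mathcal B=B(X_j,Cw_j\log M)$. We estimate its derivative there.

\textbf{Step 1: later vortices.} Let $i>j$ and $\xi^i=\tilde\omega^i-V$. The local time of vortex $i$ is at most $L\lambda_i/\lambda_j\le L/\Lambda$. By Lemma \ref{lem:confine} and \eqref{eq:crude}, $|b^i|\lesssim(\lambda_j/\lambda_i)M^{-198}\log M$ on $\supp\tilde\omega^i$. The energy estimate for $K\xi^i$ reads
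\[
 \tfrac{\rm d}{{\rm d}t}\|\xi^i\|_{-1}\le\|\nabla U\|_\infty\|\xi^i\|_{-1}+\|b^i\tilde\omega^i\|_2 .
\]
Our choice of $\Lambda$ gives $e^{\|\nabla U\|_\infty L/\Lambda}\le M^{1/2}$. With \eqref{eq:Zsize}, we obtain $\|\xi^i\|_{-1}\le M^{-197}$.

Far from the origin $KV=0$, so only $\xi^i$ contributes to the far field. It has zero mean and is supported in $B(0,C\log M)$. For $|x|\gtrsim M^{99}$, test it against a cutoff of $(x-\cdot)^{-2}-x^{-2}$, which has $\dot H^1$ norm $O(|x|^{-3}\log M)$. This gives $|\nabla u^i|\lesssim\lambda_iM^{-493}$ on $\mathcal B$. The sum over $i>j$ is $O(\lambda_jD^{-4}M^{-1})$.

\textbf{Step 2: strain on the earlier blocks.} Let $E\in\{P,O\}$, and let $S_E$ be the Lipschitz constant of $u-u^E$ on $B(X_E,\rho_E)$. Every block has zero mean, so $S_E\lesssim\sum_{F\ne E}\Gamma_F\rho_Fd_{EF}^{-3}$.

The singletons $\{i\}$, $i\ge j$, contribute $O(\lambda_jM^{-296})$ in total. By \eqref{eq:O}, the block $O$ contributes $O(\lambda_jM^{-220})$ to $S_P$, and it is present only when $d_P=M^{100}w_P$. The block $P$ contributes $O(\lambda_jM^{-231})$ to $S_O$. In all cases,
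\begin{equation}\label{eq:SE}
 S_E\lesssim M^{-10}\lambda_j(w_E/d_E)^2\le M^{-10}\Gamma_Ed_E^{-2}.
\end{equation}

\textbf{Step 3: multipoles of the earlier blocks.} Let $m_n=\int(x-X_E)^n\omega^E$. Then $m_0=0$. Symmetrizing the self-interaction and using \eqref{eq:SE}, we find for $n\ge1$
\[
 \dot m_n=\frac{\i n}{4\pi}\iint\frac{(x-X_E)^{n-1}-(x'-X_E)^{n-1}}{\bar x-\bar x'}\,\omega^E(x)\omega^E(x')\d x\d x'+O\big(nM^{-10}\Gamma_E^2\rho_E^nd_E^{-2}\big).
\]
The first term vanishes for $n=1$, equals $\overline{\cR(\omega^E)}$ for $n=2$, and is $O(n^2\Gamma_E^2\rho_E^{n-2})$ in general.

At time zero the radial parts of \eqref{eq:data} do not contribute to any $m_n$. Hence $m_1(0)=0$, and \eqref{eq:Zsize} gives $|m_n(0)|\lesssim n^2M^{-399}\lambda_j^{-1}\Gamma_E^2\rho_E^{n-2}$ for $n\ge2$. On $\mathcal B$ we have $|x-X_E|\ge d_E/2$, while $\rho_E\lesssim d_E/M$. Differentiating the expansion $\overline{u^E}=\frac1{2\pi\i}\sum_nm_n(x-X_E)^{-n-1}$, we get
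\begin{equation}\label{eq:multipole}
 \partial_x\overline{u^E}(t,x)=\frac{3\i}{2\pi(x-X_E)^4}\int_0^t\overline{\cR(\omega^E)}\d t'+O\Big(\frac{\Gamma_E^2\log M}{\lambda_jd_E^4M}\Big).
\end{equation}

For $E=O$, the whole right-hand side is $O(\lambda_jM^{-437})$ by \eqref{eq:O}. This is negligible, since then $D^{-4}=M^{-400}$.

For $E=P$, the error term is $O(\lambda_jD^{-4}M^{-1}\log M)$. By Lemma \ref{lem:confine}, $x-X_P=d_{j-1}(1+O(M^{-1}))$ on $\mathcal B$. Since $j-1$ is odd, \eqref{eq:sums} gives
\[
 \overline{\cR(\omega^P(t))}=-\Gamma_{j-1}^2\big(\cR_{j-1}(\lambda_{j-1}t)+O(M^{-1})\big).
\]
Insert this in \eqref{eq:multipole}, add the other contributions, pass to local variables, and integrate from $0$ to $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chain}]
Let $Y$ be the seed of $\tilde\omega^j$, and suppose first that $j\ne\min I$. Since $\cR_{j-1}$ is bounded and $e^{-aL}=M^{-1000}$,
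\[
 \int_0^Le^{-zt}\int_0^{\Lambda t}\cR_{j-1}(t')\d t'\d t=\frac1z\,hG(Z_{j-1})\,s_{j-1}+O(M^{-1000/\Lambda}).
\]
Proposition \ref{prop:vortex}, Lemma \ref{lem:field} and \eqref{eq:Z} give
\[
 Y=y_j-Z_js_{j-1}+O\big(D^{-4}(M^{-1/2}+M^{-1000/\Lambda})\big).
\]
By \eqref{eq:Zsize} the error is $o(|Z_j|)$. Therefore
\[
 Y=Z_j\big(s_++s_--s_{j-1}+o(1)\big).
\]
The same formula holds for $j=\min I$, by the choice of $y_j$.

Take $\epsilon=MD^{-4}$. Then $|y_j|\le\epsilon$, and $|b^j|\lesssim D^{-4}\log^2M$ on the relevant supports. Also $L\ge2a^{-1}\log(1/\epsilon)$. If $s_{j-1}\in N_\pm$, then $|Y|\gtrsim|Z_j|$, so $|Y|\ge\epsilon^{5/4}$. Thus $\tilde\omega^j$ is an $\epsilon$-perturbation. By Proposition \ref{prop:response} and the multiplicativity of $G$,
\[
 s_j=(1+o(1))\,G(Y/Z_j)=\Psi(s_{j-1})+o(1).
\]
All errors are uniform in the scale sequence, in $I$ and $j$, and in the chain. Lemma \ref{lem:cycle} completes the proof.
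\end{proof}

\section{Non-uniqueness in law}\label{sec:neg}

Let $\alpha$ and $p$ be as in Theorem \ref{thm:neg}, and choose
\[
 2-2\alpha<\gamma<2/p .
\]
Then $\gamma\in(0,1)$. Fix a large $J$ for which Proposition \ref{prop:chain} holds, and fix a scale sequence. From now on constants may depend on $J$ and on the noise, unless stated otherwise.

For a very negative integer $g_*$, to be chosen below, put $j_*=g_*J$ and
\[
 \omega_0=\sum_{j\le j_*}\omega_0^j,
\]
with $\omega_0^j$ given by \eqref{eq:data}. This function has zero mean and is supported in a small ball, so we regard it as a function on $\T^2$. It is smooth away from $0$, and
\begin{equation}\label{eq:Lp}
 |\omega_0(x)|\lesssim|x|^{-\gamma},\qquad\|\omega_0\|_p^p\lesssim M^{g_*(2-\gamma p)}.
\end{equation}

\subsection{Transmission of the signal in the presence of noise}

For $g_0<g_*$, let $I=(g_0J,j_*]\cap\Z$, and choose the starting value $s_{g_0J}\in\{s_+,s_-\}$. Let $\omega$ solve \eqref{eq:ito} with $\kappa=M^{2\alpha g_0}$ and with the smooth datum $\sum_{j\in I}\omega_0^j$. Let $\omega^j$ solve the linear equation with drift $u=K\omega$ and datum $\omega^j_0$. By (V1),
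\begin{equation}\label{eq:pieces}
 \omega=\sum_{j\in I}\omega^j,\qquad\|\omega^j_t\|_q\le\|\omega^j_0\|_q\quad(1\le q\le\infty).
\end{equation}
We define the signals $s_j$ by \eqref{eq:signal}, using the periodic version of $\cR$ in the formula for $\cR_j$.

\begin{lemma}\label{lem:noise}
There are $\bar g<0$ and $C>0$ such that the following holds whenever $g_0<g\le g_*\le\bar g$. With probability at least $1-CM^{g(\gamma-2+2\alpha)/2}$,
\begin{equation}\label{eq:impl}
 s_{j-1}\in N_\pm\ \Longrightarrow\ s_j\in N_\mp\qquad\text{for all $j$ in generation $g$}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: a moving frame.} Put $w=M^g$, $\lambda=w^{-\gamma}$, $\delta=w^{\gamma-2+2\alpha}$ and $\varrho_w=w^{-2}\varrho(\cdot/w)$. Let $X$ solve the following equation, whose coefficients are smooth in space:
\[
 \d X=(\varrho_w*u)(t,X)\d t+(\varrho_w*W)(\!\d t,X),\qquad X_0=0 .
\]
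For $i+gJ\in I$ and $t\le L$, set
\[
 \check\omega^i(t,x)=\lambda^{-1}\omega^{i+gJ}(t/\lambda,X_{t/\lambda}+wx).
\]
These functions have period $1/w$. Since $J$ is even, their data are given by \eqref{eq:data} for the shifted scale sequence. Let $\check u=\sum_i(K\check\omega^i-\int\varrho K\check\omega^i)$, where $K$ is the periodic Biot--Savart operator. For $\phi\in C_c^\infty(\R^2)$ define the residual
\[
 r^i_t(\phi)=\<\check\omega^i_t-\check\omega^i_0,\phi\>-\int_0^t\<\check\omega^i,\check u\cdot\nabla\phi\>\d s .
\]

Apply It\^o's formula to $\omega^{i+gJ}$ tested against a function translated by $X$. Three second-order terms appear: the term $\nu\Delta$, the quadratic variation of $X$, and the cross variation. They combine into one half of the covariance of
\[
 W_1(x)-(\varrho_w*W_1)(0),
\]
where $x$ is the position relative to $X$. The same increment drives the martingale part. By \eqref{eq:cov}, its variance is $O((|x|+w)^{2\alpha})$, which becomes $O(\delta(1+|x|)^{2\alpha})$ after rescaling. The rescaled viscosity is $\kappa/(\lambda w^2)\le\delta$.

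Thus $r^i(\phi)$ is the sum of a term of size $O(\delta)$ and a martingale with bracket $O(\delta)$. Hence
\[
 \E\sup_{t\le L}|r^i_t(\phi)|\le C_{i,\phi}\,\delta^{1/2},
\]
with $C_{i,\phi}$ independent of $g_0,g,g_*$. Put $r^i=0$ for absent indices. Enumerate as $(i_n,\phi_n)$ the product of $\Z$ with a countable dense set of test functions. Then
\[
 \mathcal E=\sum_{n\ge1}2^{-n}C_{i_n,\phi_n}^{-1}\sup_{t\le L}|r_t^{i_n}(\phi_n)|\qquad\text{satisfies}\qquad\E\,\mathcal E\le\delta^{1/2}.
\]
By Markov's inequality, it suffices to find $\epsilon_0>0$ such that \eqref{eq:impl} holds on every sample path that satisfies \eqref{eq:pieces}, $w\le\epsilon_0$ and $\mathcal E\le\epsilon_0$.

\textbf{Step 2: compactness.} Suppose there is no such $\epsilon_0$. Then there is a sequence of parameters and sample paths, with $w\to0$ and $\mathcal E\to0$, for which \eqref{eq:impl} fails. Pass to a subsequence along which the failing index $j-gJ$, the failing sign and the starting value are constant. We may also assume that the shifted scale sequences converge, and that the shifted index sets converge to an interval.

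The Calder\'on--Zygmund and Morrey inequalities are scale invariant. So the estimates leading to \eqref{eq:growth} hold uniformly on the expanding tori. The fields $\check u$ are therefore locally uniformly bounded, and the tails of the series defining them are locally uniformly small. As the residuals tend to zero, a further subsequence satisfies
\[
 \<\check\omega^i_t,\phi\>\to\<\omega_\infty^i(t),\phi\>
\]
for all $i$ and $\phi$, uniformly in $t\le L$. The limits are weakly continuous in time and inherit the $L^q$ bounds in \eqref{eq:pieces}.

The difference between the periodic and the planar Biot--Savart kernels tends to zero locally uniformly. The gradient of the periodic kernel is $O(|x|^{-2})$ on the period cell, uniformly in $w$. Hence vorticity at distance greater than $R$ contributes $O(R^{-2})$ to each term of $\check u$ on a given compact set. It follows that, at each time, $\check u$ converges locally uniformly to the planar velocity of $(\omega^i_\infty)$. Consequently $(\omega^i_\infty)$ is a chain.

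A chain conserves each $L^1$ norm. By \eqref{eq:pieces} and lower semicontinuity, the mass of $\check\omega^i_t$ in the period cell but outside $B(0,R)$ has upper limit at most
\[
 \|\omega^i_\infty(0)\|_1-\|\omega^i_\infty(t)\|_{L^1(B(0,R))},
\]
which tends to zero as $R\to\infty$. Since $\cR$ has a bounded kernel, $\cR(\check\omega^i_t)\to\cR(\omega^i_\infty(t))$ for each $t$. By dominated convergence, the signals converge. The limiting chain then has two consecutive signals, the first in $N_\pm$ and the second outside $\operatorname{int}N_\mp$. This contradicts Proposition \ref{prop:chain}.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm:neg}]
Recall that $\gamma>2-2\alpha$ and $\gamma p<2$. By \eqref{eq:Lp} we can choose $g_*\le\bar g$ so negative that $\|\omega_0\|_p\le\varepsilon$, $L/\lambda_{j_*}\le T$, and
\[
 C\sum_{g\le g_*}M^{g(\gamma-2+2\alpha)/2}\le\varepsilon .
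\]
Let $\omega^{g_0,\pm}$ be the viscous solution with starting value $s_{g_0J}=s_\pm$. The number of steps from $g_0J$ to $j_*$ is even. By Lemma \ref{lem:noise}, the last signal $s_{j_*}$ of $\omega^{g_0,\pm}$ lies in $N_\pm$ with probability at least $1-\varepsilon$, uniformly in $g_0$.

This signal can be read off from the total vorticity. Define
\[
 s(\omega)=\frac1{hG(Z_{j_*})\Gamma_{j_*}^2}\int_0^Le^{-zt/\Lambda}\,\cR(\omega_{t/\lambda_{j_*}})\d t .
\]
The index $j_*$ is last. So \eqref{eq:sums}, \eqref{eq:Zsize} and \eqref{eq:pieces} give, almost surely,
\[
 |s(\omega^{g_0,\pm})-s_{j_*}|\le CM^{-1+442/\Lambda},
\]
with $C$ independent of $J$. The sets $N_\pm$ do not depend on $J$ either. We may therefore assume that $J$ was chosen so large that this error is less than one third of their distance. Thus there are disjoint compact sets $N'_\pm$ with
\[
 \P\big(s(\omega^{g_0,\pm})\in N'_\pm\big)\ge1-\varepsilon\qquad\text{for all }g_0<g_* .
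\]

As $g_0\to-\infty$, the viscosity tends to zero and both initial data converge to $\omega_0$ in $L^p$. By (V2), a subsequence of $(\omega^{g_0,+},\omega^{g_0,-},W)$ converges in law. The limit consists of two admissible solutions $\omega^\pm$ with datum $\omega_0$ and a common noise.

The kernel of $\cR$ is bounded, so $\cR$ is weakly continuous on bounded subsets of $L^2(\T^2)$. Let $R$ be a common bound for the $L^2$ norms of all the data. Then the disjoint sets
\[
 \mathcal A_\pm=\Big\{\omega\in C([0,T];H^{-1}):\ \sup_t\|\omega_t\|_2\le R,\ s(\omega)\in N'_\pm\Big\}
\]
are closed. The portmanteau theorem gives $\P(\omega^\pm\in\mathcal A_\pm)\ge1-\varepsilon$.
\end{proof}

Theorem \ref{thm:sharp} follows from Theorem \ref{thm:pos} with $\beta=2$ and Theorem \ref{thm:neg} with $\varepsilon<1/2$.

\appendix

\section{Construction of the unstable vortex}\label{app}

We smooth a shielded vortex with two jumps. The instability of such vortices is classical \cite{Fli}, and a regularization of this kind is used in \cite{CFMS}. We need in addition that the angular mode $2$ dominates all the others.

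\begin{proof}[Proof of Proposition \ref{prop:vortex}]
Let $\chi\in C_c^\infty(-1,1)$ be a probability density and $\chi_\epsilon=\epsilon^{-1}\chi(\cdot/\epsilon)$. Define $V(r)$, vanishing for $r\ge2$, by
\[
 \d\mu:=-V'(r)\d r=\Big(\chi_\epsilon(r-1)-\frac{k_\epsilon}3\chi_\epsilon(r-\sqrt3)\Big)\d r .
\]
Here $k_\epsilon\to1$ is chosen so that $\int r^2\d\mu=0$, which means that $V$ has zero mean. Then $U=\i\varpi(r)x$, with $\varpi(r)=\frac12\int\min\{1,s^2/r^2\}\d\mu(s)$.

\textbf{Step 1: reduction to angular modes.} The flow of $U$ has Lipschitz constant $O(1+|t|)$. So $-U\cdot\nabla$ generates a group on $\dot H^{-1}$ with at most linear growth. The operator $\xi\mapsto K\xi\cdot\nabla V$ maps $\dot H^{-1}$ boundedly into mean-zero $L^2$ functions supported in a fixed ball, and is therefore compact. Compact perturbations do not change the essential growth bound, so that of $e^{t\cL}$ is at most zero. Hence, for each $a'>0$, the spectrum in $\{\Re\zeta\ge a'\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and $e^{t\cL}=O(e^{a't})$ on the complementary invariant subspace. For these facts see \cite[Sections IV.2 and V.3]{EN}.

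The generalized eigenspaces are rotation invariant, so they split into angular modes $m\in\Z$. The operator vanishes on mode $0$, and mode $-m$ is conjugate to mode $m$. For $m\ge1$ and $\Re\zeta>0$, inverting $\zeta+U\cdot\nabla$ amounts to dividing by $\zeta+\i m\varpi$. Generalized eigenfunctions thus have the form $-V'(r)r^{-1}\phi(r)e^{\i m\vartheta}$ with $\phi\in L^2(|\mu|)$. On such functions $\cL$ acts as
\[
 A_m\phi(r)=-\i m\varpi(r)\phi(r)+\frac\i2\int\Big(\frac{\min\{r,s\}}{\max\{r,s\}}\Big)^m\phi(s)\d\mu(s).
\]
This formula also shows, by bootstrapping, that the eigenfunctions are smooth.

\textbf{Step 2: the modes $m\ge3$.} In $\Re\<A_m\phi,\phi\>_{L^2(|\mu|)}$, only the interaction between the two layers survives. By the Cauchy--Schwarz inequality, every eigenvalue has real part at most
\[
 \frac12\Big(\frac{1+\epsilon}{\sqrt3-\epsilon}\Big)^m\Big(\frac{k_\epsilon}3\Big)^{1/2}\le\frac1{18}+o(1)\qquad(\epsilon\to0),
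\]
uniformly in $m\ge3$.

\textbf{Step 3: the modes $m=1,2$.} Rescale both layers to $(-1,1)$. Then $A_m$ converges in operator norm as $\epsilon\to0$, and $\varpi$ tends to $1/3$ and $0$ on the two layers. On functions with zero average on each layer, the limit is multiplication by imaginary constants. On functions that are constant on each layer, it is the matrix
\[
 \frac\i2\begin{pmatrix}1-\frac{2m}3&-3^{-1-m/2}\\ 3^{-m/2}&-\frac13\end{pmatrix}.
\]
For $m=1$ this matrix is nilpotent. For $m=2$ its eigenvalues are $\pm\frac1{6\sqrt3}-\frac\i6$, and the unstable eigenvector is $(1,\i\sqrt3)$. Now $\frac1{18}<\frac35\cdot\frac1{6\sqrt3}$. So, for small $\epsilon$, the operator $A_2$ has a simple eigenvalue $z$ near $\frac1{6\sqrt3}-\frac\i6$, and $z,\bar z$ are the only eigenvalues of $\cL$ with real part at least $\frac35\Re z$.

Let $\phi$ be the corresponding eigenvector of $A_2$, normalized to converge to $(1,\i\sqrt3)$, and put $\eta=-V'r^{-1}\phi\,e^{2\i\vartheta}$. Write the spectral projection of a real $\xi$ as $\Re(\ell(\xi)\eta)$. Then \eqref{eq:semigroup} follows from Step 1.

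\textbf{Step 4: the coupling constants.} As $\epsilon\to0$,
\[
 \int\phi^2\d\mu\to2,\qquad\int r^2\phi\d\mu\to1-\i\sqrt3 .
\]
Hence $\int\bar x^2\eta=2\pi\int r^2\phi\d\mu\ne0$ for small $\epsilon$. If $\overline{b(x)}=Sx$, then
\[
 -b\cdot\nabla V=\Re\big(-V'r^{-1}\,Sr^2\,e^{2\i\vartheta}\big).
\]
The operator $A_2$ is symmetric for the bilinear form $\int\phi_1\phi_2\d\mu$. Therefore $\ell(-b\cdot\nabla V)=c_1S$, with $c_1=\int r^2\phi\d\mu\big/\int\phi^2\d\mu\ne0$.
\end{proof}

\end{document}
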